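\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{blank}[theorem]{}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
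\newcommand{\calR}{\mathcal{R}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\scrS}{\mathscr{S}}
\newcommand{\scrB}{\mathscr{B}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frh}{\mathfrak{h}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cris}{\mathrm{cris}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\KS}{KS}

\begin{document}

\title{The $\mu$-ordinary locus for subvarieties of Shimura varieties and for algebraic families}
\author{Claude}
\date{Autonomous unpublished manuscript}
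\maketitle

\begin{abstract}
Wortmann showed that the $\mu$-ordinary locus is dense in the special fiber of a Shimura variety of Hodge type at a prime of good reduction. We extend this to varieties mapping to a Shimura variety, and to families which are not parametrized by one. At every prime of good reduction, density holds as soon as one tangent space is annihilated by no covector of rank one. It follows that the generic abelian cover of curves is $\mu$-ordinary in every characteristic prime to its degree. On a curve with good reduction and big monodromy modulo $p$, density holds once $p$ exceeds an explicit multiple of the Euler characteristic. Finally, every smooth projective family over a number field is generically $\mu$-ordinary, relative to its monodromy group, at all but finitely many primes.
\end{abstract}

\tableofcontents

\section{Introduction}

Consider a Shimura datum of Hodge type whose group has a reductive model $\calG$ over $\Zp$. Let $\scrS$ be Kisin's integral model \cite{Ki} with level $\calG(\Zp)$ at $p$ and sufficiently small level away from $p$, and let $\calA\to\scrS$ be its abelian scheme. We use the setting and the conventions of \cite{Wo}, and we put $k=\overline{\mathbb F}_p$. A point of $\scrS(k)$ has a Newton point $\nu$, which is bounded above by the Galois average $\bar\mu$ of the Hodge cocharacter. The point is called \emph{$\mu$-ordinary} if $\nu=\bar\mu$. In the Siegel case these are the ordinary abelian varieties.

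Density of the $\mu$-ordinary locus was proved for PEL type by Wedhorn \cite{We} and Moonen \cite{Mo}, and for Hodge type by Wortmann (\cite{Wo}, Thm.~1.1). Wortmann also showed that this locus is the open Ekedahl--Oort stratum, and that the Dieudonn\'e module with its tensors is the same at all of its $k$-points. Later work treats abelian type \cite{SZ}, parahoric level \cite{HN,KMS}, and exceptional Shimura varieties at large primes \cite{BST,MY}.

These theorems concern the whole Shimura variety. They do not decide whether a given subvariety meets the $\mu$-ordinary locus, and that question has been studied one family at a time. The generic curve is ordinary \cite{Kob}, and so are its abelian \'etale covers \cite{Na,Zh}. For ramified cyclic covers of the line, Bouw \cite{Bo} found the generic $p$-rank when $p$ is large, and in some further cases. Lin, Mantovan and Singal \cite{LMS} ask whether the generic abelian cover of the line is $\mu$-ordinary. They prove it for large $p$ and at most five branch points. In higher weight, Illusie \cite{Il} showed that the generic complete intersection is ordinary.

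In this article we prove three general density theorems. The first holds at every prime of good reduction. The cotangent space of $\scrS_k$ at a point is a module under the centralizer of the Hodge cocharacter, with one summand for each noncompact factor of the adjoint group. We say that a covector has \emph{rank one} if it is conjugate to an extreme weight vector of one summand (Def.~\ref{RankOneDef}). In the Siegel case these are the nonzero squares in $\Sym^2H^0(A,\Omega^1)$. In the unitary case they are the nonzero pure tensors.

\begin{theorem}\label{Main1}
Let $Z$ be a smooth connected variety over $k$ and let $f\colon Z\to\scrS_k$ be a morphism. Suppose that for one point $z\in Z(k)$ no covector of rank one vanishes on $df(T_zZ)$. Then the preimage of the $\mu$-ordinary locus is open and dense in $Z$.
\end{theorem}

Wortmann's density theorem is the case where $Z$ is a component of $\scrS_k$. The hypothesis allows much smaller varieties. The Siegel variety has dimension $g(g+1)/2$, while a general subspace of dimension $g$ of its tangent space already satisfies the condition. If there is a single noncompact factor, no smaller invariant cone of covectors can be used (Remark~\ref{ConeRem}). Since a product of nonzero differentials on a curve is nonzero, we obtain a complete answer to the question of \cite{LMS}.

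\begin{corollary}\label{CoverCor}
Let $\Gamma$ be a finite abelian group and let $p$ be any prime not dividing $|\Gamma|$. Consider the moduli stack over $k$ of smooth projective connected curves of genus at least $2$ with a faithful action of $\Gamma$. In each of its components, the curves whose Jacobian is $\mu$-ordinary for the associated PEL datum form a dense open subset.
\end{corollary}

The genus of the quotient curve and the number of branch points are arbitrary here.

The second theorem concerns one-dimensional families, where the tangent condition rarely holds. Let $\calU\to\scrS$ be a curve with good reduction over the Witt ring of a finite field (Example~\ref{GoodEx}). Suppose that it has genus $\gamma$ and $n$ punctures, and that $e:=2\gamma-2+n>0$. Let $N$ be the number of positive roots of $\calG$.

\begin{theorem}\label{Main2}
Suppose that the image of the geometric monodromy of the generic fiber of $\calU$ in $\calG(\Fp)$ contains the image of $\calG^{\mathrm{sc}}(\Fp)$. If $p>\frac12\,9^Ne$, then the $\mu$-ordinary locus is open and dense in the special fiber of $\calU$. In the Siegel case of genus $g\geq2$ it suffices that $p>\frac12\binom{2g}{g}^2e$.
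\end{theorem}

We prove this for crystalline local systems of any weight (Theorem~\ref{CurveThm}). The bound on $p$ has to grow at least like $\sqrt e$ (Example~\ref{SharpEx}). We do not know the optimal exponent of $e$, which thus lies between $1/2$ and $1$.

The third theorem involves no Shimura variety and makes no hypothesis on the family. Let $X\to Z$ be a smooth projective morphism over a number field, with $Z$ smooth and geometrically connected. Let $H$ be the connected algebraic monodromy group of its cohomology in some degree. At almost all primes, the points of the reduction of $Z$ have Newton points $\nu\preceq\bar\mu$ for the group $H^{\mathrm{ad}}$ (Section~\ref{FamilySec}). Here $\mu$ need not be minuscule.

\begin{theorem}\label{Main3}
At all but finitely many primes, the $\mu$-ordinary locus for $H^{\mathrm{ad}}$ is open and dense in the reduction of $Z$.
\end{theorem}

For example, in every Lefschetz pencil with infinite monodromy, the Newton and Hodge polygons of the vanishing cohomology agree generically at almost all primes (Cor.~\ref{NewtonHodgeCor}). The passage to $H$ discards the constant part of the family. This is necessary, since an elliptic curve over $\bbQ$ with complex multiplication has infinitely many supersingular primes.

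Let us describe the method. We test $\mu$-ordinarity by the Hasse--Witt operator of a single representation, and we study this operator over the function field of $Z$, without passing to the perfect closure. Its values are horizontal. So if it is nilpotent, a proper step of the Hodge filtration contains a nonzero horizontal vector. We exclude such a vector by a tangent space computation for Theorem~\ref{Main1}, by a degree estimate for Theorem~\ref{Main2}, and by a Wronskian for Theorem~\ref{Main3}.

The observation that Hasse invariants solve the Gau{\ss}--Manin equation is due to Igusa \cite{Ig} and Katz \cite{Ka}. Koblitz \cite{Kob} used first order deformations of Hasse--Witt matrices to prove generic ordinarity, and Drinfeld and Kedlaya \cite{DK} used the connection to bound the gaps between generic slopes. In Section~\ref{CurveSec} we use the Higgs--de Rham flow of Lan, Sheng and Zuo \cite{LSZ}.

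\section{General notations and conventions}

\begin{blank}\label{NewtonPrep}
We write $\sigma$ for the Frobenius of a field of characteristic $p$, and for its lift to Witt vectors. Let $G$ be a connected reductive group over $\Qp$, with a Borel pair over $\overline{\bbQ}_p$. Let $N$ be the number of positive roots and $2\rho$ their sum. The Galois average of a dominant cocharacter $\mu$ is denoted by $\bar\mu$. We write $\nu\preceq\bar\mu$ if $\bar\mu-\nu$ is a nonnegative combination of simple coroots.

Let $K$ be a finite unramified extension of $\Qp$. A crystalline homomorphism $\Gal(\overline K/K)\to G(\Qp)$ has a Newton point $\nu$ and a Hodge type $\mu$, both dominant. For a representation $R$ with weights $\lambda$, the slopes of $D_{\cris}(R)$ are the numbers $\langle\lambda,\nu\rangle$ and its filtration jumps are the numbers $\langle\lambda,\mu\rangle$. Weak admissibility, applied to representations with Galois invariant highest weight, gives $\nu\preceq\bar\mu$. We call the homomorphism $\mu$-ordinary if $\nu=\bar\mu$. For a point of $\scrS$ over the integers of $K$, this means that its reduction is $\mu$-ordinary (\cite{Wo}, Prop.~4.7).

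An absolutely irreducible representation of $G$ over $\Qp$ with lowest weight $-\lambda$ will be called \emph{$\mu$-regular} if $\langle\lambda,\alpha^\vee\rangle>0$ for each simple root $\alpha$ with $\langle\alpha,\bar\mu\rangle>0$. The representation $R_{2\rho}$ of highest weight $2\rho$ is $\mu$-regular for every $\mu$. It has dimension $3^N$. It occurs exactly once in $\bigwedge^N\Lie G$, so it is defined over the ground field.
\end{blank}

\begin{lemma}\label{DetectLem}
Let $R$ be $\mu$-regular and let $\nu\preceq\bar\mu$ be dominant. Then $\nu=\bar\mu$ if and only if $\nu$ and $\mu$ have the same smallest weight on $R$.
\end{lemma}

\begin{proof}
The two weights are $-\langle\lambda,\nu\rangle$ and $-\langle\lambda,\mu\rangle$. As $\lambda$ is Galois invariant, the latter equals $-\langle\lambda,\bar\mu\rangle$. Write $x=\bar\mu-\nu=\sum c_\alpha\alpha^\vee$ with $c_\alpha\geq0$. If $\langle\lambda,x\rangle=0$, then $c_\alpha=0$ whenever $\langle\alpha,\bar\mu\rangle>0$. For a Weyl invariant scalar product we get $(x,\bar\mu)=0$ and $(x,\nu)\geq0$. Hence $(x,x)\leq0$ and $x=0$. The converse is clear.
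\end{proof}

\begin{lemma}\label{KeyLem}
Let $F$ be the function field of a variety over a perfect field of characteristic $p$. Let $V$ be an $F$-vector space with a connection, and let $A\colon V\to V$ be a nilpotent $\sigma$-linear map with horizontal values. If $Av_0\neq0$, then some iterate $A^nv_0$ is a nonzero horizontal vector in $\ker A$.
\end{lemma}

\begin{proof}
Take the largest $n$ with $A^nv_0\neq0$. Then $n\geq1$, so $A^nv_0$ is a value of $A$.
\end{proof}

\begin{blank}\label{CrysPrep}
Let $\kappa$ be a finite field. Let $S$ be the $p$-adic completion of a smooth $W(\kappa)$-algebra such that $S/p$ is a domain, and fix a Frobenius lift $\phi$ on $S$. By a \emph{strongly divisible $F$-crystal} we mean a finite free $S$-module $\calM$ with the following structure:
\begin{enumerate}[(1)]
\item an integrable, topologically quasi-nilpotent connection;
\item a descending filtration, split by a basis $(b_l)$ with weights $w_l\in\bbZ$;
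\item a horizontal $\phi$-linear map $\Phi$ on $\calM[1/p]$ such that the elements $p^{-w_l}\Phi(b_l)$ form a basis of $\calM$.
\end{enumerate}
Condition (3) then holds for every basis which splits the filtration. It is preserved by duals and tensor products.
\end{blank}

\begin{proposition}\label{SlopeProp}
Let $\calM\neq0$ be a strongly divisible $F$-crystal with smallest weight $a$. The closed points of $\operatorname{Spec}S/p$ at which the smallest slope is $a$ form an open set. This set is nonempty if $\Fil^{a+1}(\calM/p)$ has no nonzero horizontal rational section.
\end{proposition}

\begin{proof}
The map $p^{-a}\Phi$ preserves $\calM$. Let $A$ be its reduction modulo $p$, and let $r$ be the rank of $\calM$. The slope $a$ occurs at $x$ if and only if $A_x$ is not nilpotent, that is, $A_x^r\neq0$. This condition is open. If it holds nowhere, then $A^r=0$ over the fraction field $F$ of $S/p$.

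By (3), the kernel of the $\sigma$-linear map $A$ on $\calM\otimes F$ is $\Fil^{a+1}\otimes F$, which is a proper subspace. Moreover
\[
\nabla(p^{-a}\Phi v)=(p^{-a}\Phi\otimes d\phi)(\nabla v)\equiv0\pmod p,
\]
because $d\phi$ is divisible by $p$. Now apply Lemma~\ref{KeyLem}.
\end{proof}

\section{A density criterion at every prime}

In this section $\calG$ is any reductive group scheme over $\Zp$ with connected fibers and with a Borel pair, and $\mu$ is a dominant minuscule cocharacter. We write $G\supset B\supset T$ for the fibers over $k$, and $\frg=\Lie G$. As in \cite{Wo} we put $\chi=\sigma^{-1}(\mu)$. Let $P\supset B$ be the parabolic subgroup whose Lie algebra $\frp$ is the sum of the nonnegative weight spaces of $\chi$, and let $M$ be the centralizer of $\chi$. Let $Q$ be the parabolic subgroup given by the nonpositive weights of $\mu$. The unipotent radicals are denoted by $U_P$ and $U_Q$.

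\subsection{Zips with connection}

Let $Z$ be smooth over $k$. A $G$-zip of type $\chi$ on $Z$ is a $G$-torsor $I$, together with a $P$-torsor $I_+\subset I$, a $Q$-torsor $I_-\subset I$, and an isomorphism of torsors $\iota\colon(I_+/U_P)^{(\sigma)}\to I_-/U_Q$ (\cite{Wo}, Def.~5.11). A \emph{frame} is a pair of sections $i_\pm$ of $I_\pm$ such that $\iota$ sends the class of $i_+^{(\sigma)}$ to the class of $i_-$. Frames exist \'etale locally. A frame defines a morphism $h\colon Z\to G$ by $i_-=i_+h$.

A zip over $k$ is determined by such an element $h\in G(k)$. We call it \emph{$\mu$-ordinary} if $\tilde h\mu(p)$ has Newton point $\bar\mu$, where $\tilde h\in\calG(W(k))$ lifts $h$. By (\cite{Wo}, Prop.~6.7 and Prop.~7.2) this depends neither on the frame nor on the lift, and a point of $\scrS(k)$ is $\mu$-ordinary if and only if its zip is.

A connection on $I$ has connection forms $\theta_\pm\in\frg\otimes\Omega^1_Z$ with respect to $i_\pm$. On the bundle attached to a representation it is given by $d+\theta_\pm$ in the trivialization $i_\pm$.

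\begin{definition}
A \emph{zip with connection} is a $G$-zip of type $\chi$ with a connection on $I$ such that $\theta_-\in\Lie(U_Q)\otimes\Omega^1_Z$ for every local frame. Its \emph{Kodaira--Spencer map} at a point $z$ is
\[
\KS_z\colon T_zZ\longrightarrow\frg/\frp,\qquad\partial\longmapsto\theta_+(\partial)\bmod\frp .
\]
\end{definition}

A change of frame alters $\KS_z$ by the action of an element of $P$.

\begin{example}\label{ShimEx}
The zip on $\scrS_k$ is built from the trivializations of $\calV=H^1_{\dR}(\calA/\scrS_k)$ which respect the tensors (\cite{Wo}, Constr.~5.13). The tensors are horizontal, so the Gau{\ss}--Manin connection induces a connection on $I$. The conjugate filtration $D\subset\calV$ is horizontal. The inverse Cartier isomorphisms are horizontal for the canonical connections on the Frobenius pullbacks (\cite{Ka}, \S2.3). Hence $i_-$ induces horizontal trivializations of $D$ and of $\calV/D$. This says that $\theta_-$ has weight $-1$ under $\mu$, so we have a zip with connection.

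Its Kodaira--Spencer maps are isomorphisms, by the description of the complete local rings in (\cite{Ki}, 1.5 and 2.3.5). We use them to identify the cotangent spaces of $\scrS_k$ with $(\frg/\frp)^*$.
\end{example}

\begin{definition}\label{RankOneDef}
For a simple root $\alpha$ which is not a root of $M$, let $\xi_\alpha\in(\frg/\frp)^*$ be a nonzero linear form vanishing on all root spaces except $\frg_{-\alpha}$. Over an algebraically closed field, a covector has \emph{rank one} if it is a nonzero multiple of a $P$-conjugate of some $\xi_\alpha$.
\end{definition}

Since $\chi$ is minuscule, $U_P$ acts trivially on $\frg/\frp$. Since $\alpha$ is simple, the line through $\xi_\alpha$ is stable under the negative Borel subgroup of $M$. So the lines of rank one form a closed subvariety of the projective space of $(\frg/\frp)^*$. For a zip with connection on $Z$, it follows that the set of points $z$ at which some covector of rank one vanishes on the image of $\KS_z$ is closed in $Z$.

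Let $\scrB$ be the scheme of Borel subgroups of $\calG$.

\begin{lemma}\label{BorelLem}
Let $B'$ be a Borel subgroup of $G$ over an algebraically closed extension of $k$. If its $P$-orbit in $\scrB$ is not open, then some covector of rank one vanishes on $(\frp+\Lie B')/\frp$.
\end{lemma}

\begin{proof}
Let $B_-$ be opposite to $B$. After conjugating by $P$ we have $B'=wB_-w^{-1}$, where $w$ is the shortest element of its coset $W_Mw$ in the Weyl group. The orbit of $B_-$ is open, so $w\neq1$. Choose a simple root $\alpha$ with $w^{-1}\alpha<0$. By minimality of $w$, it is not a root of $M$. Then $-\alpha$ is a root neither of $P$ nor of $B'$, and $\xi_\alpha$ has the required property.
\end{proof}

\subsection{The density theorem}

Let $\tilde R$ be the dual of $H^0(\scrB,\omega_{\scrB}^{-1})$. It is a $\calG$-stable lattice in $R_{2\rho}$. Put $R=\tilde R\otimes k$. The anticanonical map $\scrB_k\to\mathbb P(R)$ is a closed immersion (\cite{Ja}, II.8.5), and its image lies in no hyperplane. The smallest weight of $\chi$ on $R$ is $a=-\langle2\rho,\mu\rangle$, and this is also the smallest weight of $\mu$. Let $\pr$ be the projection of $R$ onto the weight space of $\chi$ of weight $a$. For an extension $F$ of $k$ and $h\in G(F)$ we define a $\sigma$-linear operator
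\[
A_h=h\circ\sigma\circ\pr\qquad\text{on }R\otimes_kF=\tilde R\otimes_{\Zp}F.
\]

\begin{lemma}\label{HWLem}
The zip defined by $h\in G(k)$ is $\mu$-ordinary if and only if $A_h$ is not nilpotent.
\end{lemma}

\begin{proof}
We have $\tilde h\mu(p)\circ\sigma=\tilde h\circ\sigma\circ\chi(p)$. After multiplication by $p^{-a}$, this operator preserves $\tilde R\otimes W(k)$ and reduces to $A_h$. So $a$ is its smallest slope if and only if $A_h$ is not nilpotent. Now apply Lemma~\ref{DetectLem}.
\end{proof}

\begin{theorem}[cf.\ Thm.~\ref{Main1}]\label{ZipThm}
Consider a zip with connection on a smooth connected variety $Z$ over $k$. Suppose that for some $z\in Z(k)$ no covector of rank one vanishes on the image of $\KS_z$. Then the $\mu$-ordinary locus is open and dense in $Z$.
\end{theorem}

\begin{proof}
Openness follows from Lemma~\ref{HWLem}. To prove that the locus is nonempty, we may replace $Z$ by a connected affine \'etale neighborhood of $z$ which carries a frame. Let $F$ be its function field, let $h\in G(F)$ be given by the frame, and put $A=A_h$. We give $R\otimes F$ the connection $\nabla=d+\theta_+$.

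The values of $A$ are horizontal. Indeed, in the trivialization $i_-$ the vector $Av$ becomes $\sigma(\pr v)$. Its coordinates are $p$-th powers, so it is killed by $d$. It lies in the smallest weight space of $\mu$, so it is killed by $\theta_-\in\Lie(U_Q)\otimes\Omega^1$.

Let $C\subset R$ be the affine cone over $\scrB_k$. It is stable under $G$ and $\sigma$. As it is closed, it is also stable under $\pr=\lim_{t\to0}t^{-a}\chi(t)$. Thus $A$ preserves $C(F)$. Since $C$ spans $R$, there is a $v_0\in C(k)$ with $\pr v_0\neq0$, and then $Av_0\neq0$.

Suppose that $Z$ has no $\mu$-ordinary point. Then $A$ is nilpotent by Lemma~\ref{HWLem}. So Lemma~\ref{KeyLem} yields a vector
\[
0\neq v\in C(F)\qquad\text{with}\qquad\nabla v=0,\quad\pr v=0 .
\]
Let $B'$ be the Borel subgroup over $F$ which corresponds to the line $[v]$. The variety $\scrB_k$ is a finite union of $P$-orbits, so $[v]\in Y(F)$ for one such orbit $Y$. The kernel of $\pr$ is $P$-stable and contains $v$. Hence $Y$ lies in a proper linear subspace of $\mathbb P(R)$, and $Y$ is not open.

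Let $\partial$ be a $k$-derivation of $F$. Because $Y$ is defined over $k$, the derivative $\partial[v]$ is tangent to $Y$. The intersection $P\cap B'$ is smooth, so the tangent space of $Y$ at $[v]$ is the image of $\frp_F$ in $\frg_F/\Lie B'$. The equation $\partial v=-\theta_+(\partial)v$ now shows that
\[
\theta_+(\partial)\in\frp_F+\Lie B'\qquad\text{for all }\partial .
\]
By Lemma~\ref{BorelLem}, some covector of rank one vanishes on the image of the Kodaira--Spencer map at the geometric generic point. This property is closed, so it also holds at $z$. That contradicts the hypothesis.
\end{proof}

Theorem~\ref{Main1} follows by pulling back the zip of Example~\ref{ShimEx} along $f$.

\begin{remark}\label{ConeRem}
Suppose that the adjoint Shimura datum has exactly one noncompact real factor. Then the lines of rank one form a single $P$-orbit. All Ekedahl--Oort strata of $\scrS_k$ are nonempty (see \cite{MY}), so there is a stratum of codimension one, and it contains no $\mu$-ordinary point. By Theorem~\ref{Main1} its conormal lines have rank one. Hence every $P$-stable cone of covectors for which Theorem~\ref{Main1} is true contains the covectors of rank one.
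\end{remark}

\subsection{Abelian covers of curves}

\begin{proof}[Proof of Corollary~\ref{CoverCor}]
As $p\nmid|\Gamma|$, the moduli stack is smooth, even over $W(k)$. Its tangent space at a curve $Y$ is $H^1(Y,T_Y)^\Gamma$, which is dual to $H^0(Y,\Omega_Y^{\otimes2})^\Gamma$. Let $Z$ be a connected \'etale chart.

The Jacobians with their polarization and $\Gamma$-action belong to a PEL datum for the algebra $\bbQ[\Gamma]$, with the involution given by inversion on $\Gamma$. This datum is unramified at $p$ and has only factors of types $A$ and $C$. So its group $\calG$ of $\Gamma$-linear symplectic similitudes is reductive over $\Zp$ with connected fibers. De Rham cohomology defines a $G$-zip on $Z$, whose fibers are the truncations of the Dieudonn\'e modules with their additional structure (see \cite{VW}). It is a zip with connection by the argument of Example~\ref{ShimEx}.

Write $\omega=H^0(Y,\Omega_Y)=\bigoplus\omega_\psi$, where $\psi$ runs over the characters $\Gamma\to k^\times$. Then
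\[
(\frg/\frp)^*=(\Sym^2\omega)^\Gamma=\bigoplus_{\psi^2=1}\Sym^2\omega_\psi\ \oplus\bigoplus_{\{\psi,\psi^{-1}\},\ \psi^2\neq1}\omega_\psi\otimes\omega_{\psi^{-1}} .
\]
The covectors of rank one are the nonzero elements $u^2$ in a summand of the first kind and $u\otimes u'$ in a summand of the second kind. The Kodaira--Spencer map is given by the cup product $H^1(Y,T_Y)\otimes\omega\to H^1(Y,\calO_Y)$. By Serre duality its transpose is the multiplication map
\[
(\Sym^2\omega)^\Gamma\longrightarrow H^0(Y,\Omega_Y^{\otimes2})^\Gamma .
\]
Since $Y$ is integral, this map kills no covector of rank one. Theorem~\ref{ZipThm} applies.
\end{proof}

\section{Curves with good reduction}\label{CurveSec}

Let $p>2$, let $\kappa$ be a finite field, and put $K=W(\kappa)[1/p]$. Let $\calC$ be a smooth proper curve over $W(\kappa)$ with geometrically connected fibers. Let $\calD\subset\calC$ be a divisor which is \'etale over $W(\kappa)$, and put $\calU=\calC\setminus\calD$. We write $\Omega$ for the sheaf of logarithmic differentials on $\calC_\kappa$, and we assume that $e=\deg\Omega>0$.

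\subsection{Fontaine--Laffaille modules}

We use Faltings' category of logarithmic Fontaine--Laffaille modules on $(\calC,\calD)$, always with weights in an interval of length at most $p-2$. We need the following facts.

\begin{enumerate}[(F1)]
\item (\cite{Fa}, Ch.~II, in particular Thms.~2.1, 2.6 and 2.6$'$.) There is an exact, fully faithful functor $\mathbb T$ from these modules to $\Zp$-representations of $\pi_1(\calU_K)$. We take its covariant form. It preserves ranks, and its image is closed under subquotients. It is compatible with extension of $\kappa$, with duals, and with tensor products within the permitted range of weights. If $\mathbb T(\calM)$ is torsion free, then $\calM$ is a strongly divisible $F$-crystal locally on $\calU$. Its fiber at an unramified point $z$ of $\calU$ is then a lattice in $D_{\cris}(\mathbb T(\calM)_z[1/p])$.

\item (\cite{LSZ}; \cite{LSYZ} in the logarithmic case.) A module killed by $p$ is the same as a vector bundle $V$ on $\calC_\kappa$ with a connection $\nabla\colon V\to V\otimes\Omega$, a Griffiths transversal filtration by subbundles, and an isomorphism
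\[
\varphi\colon C^{-1}(\gr V,\gr\nabla)\xrightarrow{\ \sim\ }(V,\nabla).
\]
Here $C^{-1}$ is the inverse Cartier functor on Higgs bundles $(E,\vartheta)$ with $\vartheta^{p-1}=0$. It is exact. Locally $C^{-1}(E,\vartheta)$ is the Frobenius pullback of $E$, with connection $\nabla^{\mathrm{can}}+\frac{d\phi}{p}(\vartheta)$ for a logarithmic Frobenius lift $\phi$. The gluing maps are unipotent. In particular $\deg C^{-1}(E)=p\deg E$, and the residues of the connection are nilpotent.
\end{enumerate}

\begin{definition}
Let $\calG\subset\GL(\Lambda)$ be a reductive group scheme over $\Zp$ with connected fibers. A homomorphism $\eta\colon\pi_1(\calU_K)\to\calG(\Zp)$ is \emph{Fontaine--Laffaille of width $w$} if $\Lambda=\mathbb T(\calM)$ for a module $\calM$ with weights in an interval of length $w\leq p-2$. A closed point of $\calU_\kappa$ is \emph{$\mu$-ordinary} if the restriction of $\eta$ to an unramified lift of it is $\mu$-ordinary.
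\end{definition}

The choice of lift does not matter, because the isocrystal of $\calM$ at a lift depends only on its reduction.

\begin{example}\label{GoodEx}
By (\cite{Fa}, Thm.~6.2), the cohomology in degree $w\leq p-2$ of a proper semistable family over $(\calC,\calD)$ is Fontaine--Laffaille of width $w$, if it is torsion free.

Now consider a morphism $\calU\to\scrS$. By Zarhin's trick, $(\calA\times\calA^\vee)^4$ defines a map from $\calU$ to a Siegel moduli space with principal polarization. We say that $\calU\to\scrS$ has \emph{good reduction} if this map extends to a morphism from $\calC$ to a smooth toroidal compactification as in (\cite{FC}, Ch.~VI). This is no condition if $\calD=\emptyset$. On the compactification, the first cohomology of the universal abelian scheme comes from a logarithmic Fontaine--Laffaille module with weights $0$ and $1$ (\cite{FC}, VI.6). We pull it back and pass to a direct summand. This shows that the monodromy $\pi_1(\calU_K)\to\calG(\Zp)$ is Fontaine--Laffaille of width $1$.
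\end{example}

The next lemma is due to Lan, Sheng and Zuo \cite{LSZ}. We include the argument in the form we need.

\begin{lemma}\label{StableLem}
Let $V$ be a Fontaine--Laffaille module killed by $p$.
\begin{enumerate}[(i)]
\item We have $\deg V=0$. The degree of a $\nabla$-stable subbundle of $V$ is at most $0$ and is divisible by $p$. Every Higgs subsheaf of $\gr V$ has degree at most $0$.
\item If $\pi_1(\calU_{\overline K})$ acts absolutely irreducibly on $\mathbb T(V)$, then $0$ and $V$ are the only $\nabla$-stable subbundles of degree $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $\deg V=p\deg\gr V=p\deg V$, so $\deg V=0$. Let $V'$ be a $\nabla$-stable subbundle. With the induced filtration, $\gr V'$ is a Higgs subsheaf of $\gr V$ of the same rank and degree as $V'$. Let $E'$ be its saturation, and put $\Psi(V')=\varphi(C^{-1}E')$. This is a $\nabla$-stable subbundle of the same rank, and
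\[
\deg\Psi(V')=p\deg E'\geq p\deg V' .
\]
The degrees of subbundles of $V$ are bounded above. Iterating $\Psi$, we conclude that $\deg V'\leq0$. Applying this to $C^{-1}$ of the saturation of a Higgs subsheaf gives the last assertion. The residues of $\nabla$ are nilpotent, so $\det V'$ carries a connection without poles. Its degree is therefore divisible by $p$.

(ii) If $\deg V'=0$, then the displayed inequality and (i) show that $\gr V'$ is saturated and that $\deg\Psi(V')=0$. Since $\kappa$ is finite, $V$ has only finitely many subbundles of degree $0$. Replacing $V'$ by an iterate, we may assume that $\Psi^m(V')=V'$ for some $m\geq1$.

Put $q=p^m$ and enlarge $\kappa$ so that it contains $\Fq$. Then $V\otimes_{\Fp}\Fq$ is a sum of $m$ copies of $V$, which are permuted cyclically by $\varphi$. Thus $\bigoplus_{j\in\bbZ/m}\Psi^j(V')$ is an $\Fq$-stable subobject of $V\otimes\Fq$. By (F1) it gives a subrepresentation of $\mathbb T(V)\otimes\Fq$ whose dimension over $\Fq$ is the rank of $V'$. Hence this rank is $0$ or the rank of $V$.
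\end{proof}

\subsection{The bound on the prime}

\begin{proposition}\label{DegreeProp}
Let $V$ be a Fontaine--Laffaille module killed by $p$, of rank $r$ and smallest weight $a$. Suppose that $\pi_1(\calU_{\overline K})$ acts absolutely irreducibly on $\mathbb T(V)$ and that $p>\binom{r-1}{2}e$. Then $\Fil^{a+1}V$ has no nonzero horizontal rational section.
\end{proposition}

\begin{proof}
Put $V_0=V$ and $V_1=\Fil^{a+1}V$. For $j\geq1$ let $V_{j+1}$ be the kernel of the linear map $V_j\to(V/V_j)\otimes\Omega$ induced by $\nabla$. This is a descending chain of subbundles. It is strictly decreasing until it becomes constant, and its limit $V_\infty$ is $\nabla$-stable. A horizontal rational section of $V_1$ lies in every $V_j$. So it suffices to show that $V_\infty=0$. Assume the contrary.

For $j\geq1$ we have $\nabla V_j\subset V_{j-1}\otimes\Omega$. Hence $\nabla$ induces injections
\[
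V_j/V_{j+1}\hookrightarrow(V_{j-1}/V_j)\otimes\Omega\hookrightarrow\dots\hookrightarrow\gr^aV\otimes\Omega^{\otimes j}.
\]
The Higgs field vanishes on $\gr^aV$. By Lemma~\ref{StableLem}(i), all subsheaves of $\gr^aV$ therefore have degree at most $0$. If $r_j$ is the rank of $V_j/V_{j+1}$, we obtain $\deg(V_j/V_{j+1})\leq jr_je$.

The indices $j$ with $r_j>0$ form an initial segment of $\{0,1,2,\dots\}$, and $\sum r_j\leq r-1$. It follows that
\[
0\leq-\deg V_\infty=\sum_j\deg(V_j/V_{j+1})\leq\bigl(0+1+\dots+(r-2)\bigr)e<p .
\]
As $p$ divides $\deg V_\infty$, this degree is $0$. Since $0\neq V_\infty\neq V$, this contradicts Lemma~\ref{StableLem}(ii).
\end{proof}

\begin{theorem}[cf.\ Thm.~\ref{Main2}]\label{CurveThm}
Let $\eta\colon\pi_1(\calU_K)\to\calG(\Zp)\subset\GL(\Lambda)$ be Fontaine--Laffaille of width $w$, with Hodge type $\mu$ at all unramified points. Let $R$ be a saturated $\calG$-stable sublattice of rank $r$ in $\Lambda^{\otimes m_1}\otimes(\Lambda^*)^{\otimes m_2}$ such that $R[1/p]$ is $\mu$-regular. Suppose that
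\begin{enumerate}[(a)]
\item $\pi_1(\calU_{\overline K})$ acts absolutely irreducibly on $R/p$;
\item $p\geq(m_1+m_2)w+2$ and $p>\binom{r-1}{2}e$.
\end{enumerate}
Then the $\mu$-ordinary locus is open and dense in $\calU_\kappa$.
\end{theorem}

\begin{proof}
By (F1) and the first inequality in (b), we have $R=\mathbb T(\calR)$ for a Fontaine--Laffaille module $\calR$. Locally on $\calU$ it is a strongly divisible $F$-crystal. Its smallest weight $a$ is the smallest weight of $\mu$ on $R$. We apply Prop.~\ref{DegreeProp} to $\calR/p$. Then Prop.~\ref{SlopeProp} shows that the points at which the smallest slope of $\calR$ is $a$ form a dense open set. By Lemma~\ref{DetectLem} these are the $\mu$-ordinary points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main2}]
We may assume $N\geq1$. By Example~\ref{GoodEx} we have $w=1$. Embed $R_{2\rho}$ into $\End(\Lambda)^{\otimes N}[1/p]$ through $\bigwedge^N\Lie\calG[1/p]$, and let $R$ be its intersection with $\End(\Lambda)^{\otimes N}$. Then $r=3^N$ and $m_1+m_2=2N$, so (b) follows from $p>\frac12\,9^Ne$.

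For every positive root $\alpha$ we have $\langle3\rho,\alpha^\vee\rangle\leq3N\leq p$. Thus $2\rho$ lies in the closure of the lowest alcove, and $R/p$ is an absolutely simple module for the algebraic group (\cite{Ja}, II.5.6). Its highest weight is restricted. By Steinberg's theorem \cite{St} it remains absolutely simple for $\calG^{\mathrm{sc}}(\Fp)$. This gives (a).

In the Siegel case we take for $R$ the primitive part of $\bigwedge^g\Lambda\subset\Lambda^{\otimes g}$. It is $\mu$-regular, and $r\leq\binom{2g}{g}$. The assumed bound implies $p\geq2g+1$. So the highest weight again lies in the closure of the lowest alcove and is restricted, and (a) and (b) follow in the same way.
\end{proof}

\begin{example}\label{SharpEx}
We show that the bound in Theorem~\ref{Main2} cannot be replaced by one of order $o(\sqrt e)$. Fix $g\geq3$ and $n\geq3$, and put $d=g(g+1)/2$. Let $Y$ be the minimal compactification of a component of the Siegel moduli space of level $n$ over $\bbZ[\zeta_n,1/n]$. Let $\omega$ be its ample Hodge line bundle, and fix $m$ such that $\omega^m$ is very ample. For large $p$ the bundle $\omega^{p-1}$ is very ample, and all sections of $\omega^{p-1}$ and $\omega^m$ lift from characteristic $p$.

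The map from the moduli space to the stack of zips is smooth (\cite{Wo}, Thm.~5.15). So away from the boundary, the zero scheme of the Hasse invariant is smoothly equivalent to the Schubert divisor of the Lagrangian Grassmannian. Its singular locus therefore has codimension at least $3$ in $Y_k$, and so does the boundary. Hence the Hasse invariant and $d-2$ general sections of $\omega^m$ cut out a smooth proper curve inside the moduli space. It is defined over a finite field $\kappa$ and has no ordinary point.

Lifting the $d-1$ equations gives a smooth proper curve $\calC$ over $W(\kappa)$. The possible lifts are Zariski dense in the spaces of sections over $K$. By Bertini's irreducibility theorem we can choose them so that the level $p$ cover stays connected over $\calC_{\overline K}$. The geometric monodromy modulo $p$ is then $\Sp_{2g}(\Fp)$. By adjunction,
\[
e=\bigl(g+p+(d-2)m\bigr)(p-1)\,m^{d-2}(\omega^d)=O(p^2).
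\]
\end{example}

\section{Ordinary loci for arbitrary families}\label{FamilySec}

This section depends only on Section~2. Let $E\subset\bbC$ be a number field and let $Z$ be a smooth geometrically connected variety over $E$. Let $X\to Z$ be smooth and projective, and fix a degree $i$. The statements below are insensitive to finite extensions of $E$ and to finite \'etale covers of $Z$, and we make such changes freely.

Choose $z_0\in Z(E)$ and put $V=H^i(X_{z_0}(\bbC),\bbQ)$. We may assume that the Zariski closure $H\subset\GL(V)$ of the monodromy group is connected. It is then semisimple (\cite{De1}, 4.2.9). By a theorem of Serre (see \cite{LP}, Prop.~6.14), we may also assume that the image of $\Gal(\overline E/E)$ in $\GL(V\otimes\Qp)$ has connected Zariski closure for all $p$ at once. Then the same holds for the arithmetic fundamental group $\pi_1(Z)$. This group normalizes $H_{\Qp}$, so it acts on $\frh=\Lie H$ through homomorphisms
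\[
\eta_p\colon\pi_1(Z)\longrightarrow H^{\mathrm{ad}}(\Qp).
\]

Extend the family to a smooth projective family over a smooth $\calO_E[1/n]$-scheme $\calZ$ with geometrically integral fibers, where $n$ is divisible by the ramified primes. Let $v\nmid n$ be a prime of $E$ above $p$. Let $x$ be a closed point of the fiber $\calZ_v$ and let $z$ be an unramified lift of $x$. The faithful representation $\frh\otimes\Qp$ of $H^{\mathrm{ad}}$ is contained in $\End(V\otimes\Qp)$, so the restriction of $\eta_p$ to $z$ is crystalline. We call $x$ \emph{$\mu$-ordinary} if this restriction is $\mu$-ordinary in the sense of \ref{NewtonPrep}. The proof below shows that the choice of $z$ does not matter.

If $H$ is trivial there is nothing to prove, so we assume $H\neq1$. The first task is to find a de Rham realization of the representation $R_{2\rho}$ of $H^{\mathrm{ad}}$.

\begin{construction}\label{RConstr}
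The group $H$ is reductive and $V$ is self-dual. So there is an $m_0$ such that $\frh$ is the annihilator in $\End(V)$ of the spaces $(V^{\otimes m})^H$ for $m\leq m_0$. Let $Y_m$ be a smooth compactification over $E$ of the $m$-th fiber power of $X$ over $Z$. By the theorem of the fixed part (\cite{De1}, 4.1.1), at every point $z$ the monodromy invariants are the image of
\[
H^{im}(Y_m)\longrightarrow H^{im}(X_z^m)\longrightarrow H^i(X_z)^{\otimes m}.
\]
These maps are the restriction and the K\"unneth projection. They exist in Betti, \'etale and de Rham cohomology, and they commute with the comparison isomorphisms.

Put $\calV=H^i_{\dR}(X/Z)$, and let $\frh_{\dR}\subset\End(\calV)$ be the annihilator of the de Rham images. It is a $\nabla$-stable bundle of Lie algebras over $Z$, which corresponds over $\bbC$ to the local system $\frh$. At a point $z$ with values in a finite extension of $E_v$ we have $D_{\dR}((\frh\otimes\Qp)_z)=\frh_{\dR,z}$.

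Every highest weight of $\bigwedge^N\frh$ is at most $2\rho$. So $R_{2\rho}$ is the eigenspace of the Casimir operator for its largest eigenvalue, which is a rational number. The Casimir operator is built from the Lie bracket alone. The corresponding eigenspace in $\bigwedge^N\frh_{\dR}$ is therefore a $\nabla$-stable subbundle
\[
\calR\subset\calT:=\End(\calV)^{\otimes N}
\]
which is defined over $E$. We give it the induced filtration. It has two properties:
\begin{enumerate}[(1)]
\item The local system of $\calR_{\bbC}$ is $R_{2\rho}\otimes\bbC$, and is thus irreducible.
\item For $z$ as above, $\calR_z=D_{\dR}((R_{2\rho}\otimes\Qp)_z)$ as filtered subspaces of $\calT_z$.
\end{enumerate}
\end{construction}

\begin{proof}[Proof of Theorem~\ref{Main3}]
We enlarge $n$ so that the following hold. The Hodge cohomology sheaves of the family over $\calZ$ are locally free, and the Hodge spectral sequence degenerates. The bundle $\calR$ extends to a $\nabla$-stable subbundle of $\calT$ over $\calZ$, and $\gr\calR$ is a subbundle of $\gr\calT$. All primes $p\leq i+1$ divide $n$. Let $a$ be the smallest weight of $\calR$.

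\emph{Step 1: $\calR$ is a strongly divisible $F$-crystal at every $v\nmid n$.} We work on the $v$-adic completion of a small affine open subset of $\calZ$, with a Frobenius lift. There $\calV$ is a strongly divisible $F$-crystal (\cite{Fa}, Thm.~6.2), and hence so is $\calT$.

At the Teichm\"uller lift $z$ of a closed point, $\Phi$ specializes to the crystalline Frobenius of $\calT_z[1/p]$. By (2), the subspace $\calR_z[1/p]$ is $D_{\cris}$ of a subrepresentation, so it is stable under this Frobenius. A function which vanishes at all Teichm\"uller points is zero. Thus $\Phi$ preserves $\calR[1/p]$.

Choose a basis $(b_l)$ of $\calT$ which splits the filtration and contains a basis of $\calR$. For $b_l\in\calR$ the elements $p^{-w_l}\Phi(b_l)$ lie in $\calT\cap\calR[1/p]=\calR$, and they are part of a basis of $\calT$. So they form a basis of $\calR$, as claimed.

By (2) and Lemma~\ref{DetectLem}, a point $x$ is $\mu$-ordinary if and only if the smallest slope of the $F$-crystal $\calR$ at $x$ is $a$. This does not depend on the lift of $x$, and it is an open condition by Prop.~\ref{SlopeProp}.

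\emph{Step 2: for almost all $v$, the bundle $\Fil^{a+1}\calR$ has no nonzero horizontal rational section on $\calZ_v$.} Choose a nonempty affine open subset of $Z$ on which $\Omega^1_Z$ and the graded pieces of $\calR$ are free. Let $(\partial_j)$ be a basis of its vector fields. Let $\xi$ run through a basis of the annihilator of $\Fil^{a+1}\calR$ in $\calR^*$, which is nonzero. The sections
\[
\nabla_{\partial_{j_1}}\cdots\nabla_{\partial_{j_s}}\xi\qquad(s\geq0)
\]
span a nonzero $\nabla$-stable subspace of the generic fiber of $\calR^*$. By (1) they span the whole generic fiber. Choose a basis among them, and let $\Delta\neq0$ be its determinant with respect to a basis of $\calR^*$.

For almost all $v$, these finitely many data are integral at the generic point of $\calZ_v$, and $\Delta$ is a unit there. Let $u$ be a horizontal rational section of $\Fil^{a+1}\calR$ on such a fiber. Differentiating the equations $\xi(u)=0$ shows that all the displayed sections vanish on $u$. Hence $u=0$.

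By Steps 1 and 2 and Prop.~\ref{SlopeProp}, the $\mu$-ordinary locus is nonempty for almost all $v$. As $\calZ_v$ is irreducible, it is dense.
\end{proof}

By Construction~\ref{RConstr}, the quotient $V'=V/V^H$ has \'etale, de Rham and crystalline realizations. So it has a Hodge polygon, and a Newton polygon at every closed point of $\calZ$.

\begin{corollary}\label{NewtonHodgeCor}
Suppose that $H$ acts absolutely irreducibly on $V'\neq0$. For almost all $v$ such that $H_{\Qp}$ is split, the Newton and Hodge polygons of $V'$ coincide on a dense open subset of $\calZ_v$. If $H=\Sp(V')$ or $H=\SO(V')$, this holds for almost all $v$.
\end{corollary}

\begin{proof}
The group $\pi_1(Z)$ acts on $H_{\Qp}$ by inner automorphisms. By Schur's lemma it therefore acts on $V'\otimes\Qp$ through the group $\mathbb G_m\cdot H$. For this group, $\bar\mu-\nu$ lies in the span of the coroots. So it vanishes at every point which is $\mu$-ordinary for $H^{\mathrm{ad}}$. By Theorem~\ref{Main3} it remains to check that $\bar\mu=\mu$.

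This is clear if $H_{\Qp}$ is split, symplectic, or odd orthogonal. In the even orthogonal case the degree $i$ is even. The Hodge weights of $V'$ are symmetric about $i/2$. They have no gaps, since Griffiths transversality would otherwise make a proper nonzero step of the Hodge filtration horizontal. So the weight $i/2$ occurs. The last coordinate of the dominant cocharacter of $H^{\mathrm{ad}}$ defined by $\mu$ is then zero, and $\mu$ is Galois invariant.
\end{proof}

The last assertion applies to the vanishing cohomology of every Lefschetz pencil with infinite monodromy, by (\cite{De2}, 4.4).

\end{document}
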